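\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\PGL{\operatorname{PGL}}
\def\ad{\operatorname{ad}}
\def\Lie{\operatorname{Lie}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Rigid Triples in All Simple Algebraic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple algebraic group in characteristic different from $2$ we
construct an explicit family of rigid triples with as many parameters as the
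rank. The proof is uniform and uses neither characters nor a computer. The
triples of Guralnick--Malle and Guralnick--L\"ubeck--Yu are special members.
We deduce that each of the simple groups $E_6(p)$ and ${}^2E_6(p)$ is a
regular Galois group over $\QQ$ for a set of primes of density $127/128$, and
that Yun's triple in $E_7$ generates a thin subgroup of $E_7(\ZZ)$.
\end{abstract}

\maketitle

\section{Introduction}

Most known realizations of finite simple groups as Galois groups over $\QQ$
come from rigid tuples, see \cite{MM}. Among the exceptional groups, $G_2(p)$
was treated in \cite{FF,Th}, $E_8(p)$ by Guralnick and Malle \cite{GM}
following work of Yun \cite{Yun}, and $F_4(p)$ by Guralnick, L\"ubeck and Yu
\cite{GLY}, in each case for all good primes. Earlier, Malle \cite{Ma} had
used triples containing a regular semisimple element to obtain results under
congruence conditions on $p$.

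In general linear groups rigidity has a conceptual explanation. Its prototype
is Levelt's theorem, which writes down the hypergeometric triples and shows
that they are unique \cite{BH,Ka}. In the large exceptional groups each triple
has needed its own estimate of a structure constant by Deligne--Lusztig
theory. Such an estimate neither exhibits the triple nor explains it. Here we
prove an analogue of Levelt's theorem for all simple groups.

Let $k$ be an algebraically closed field of characteristic different from $2$.
Let $G$ be a simple group of adjoint type over $k$, of rank $r$ and with $N$
positive roots. Fix a pinning: a Borel subgroup $B=UT$ and homomorphisms
$\varphi_i\colon\SL_2\to G$ for the simple roots $\alpha_i$. Let
$w_0=s_{i_1}\cdots s_{i_N}$ be the longest element of the Weyl group $W$, let
$\gamma$ be the pinned automorphism inducing $-w_0$, and set
$\hat G=G\langle\gamma\rangle$. Put
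\[ n_i=\varphi_i\mat0{-1}10,\qquad b_i=\varphi_i\mat2{-1}10, \]
\[ \theta=n_{i_1}\cdots n_{i_N}\gamma,\qquad
   \Delta=b_{i_1}\cdots b_{i_N}\gamma,\qquad v=\Delta\theta^{-1}. \]
Then $\theta$ is a Chevalley involution and $v$ is regular unipotent. Let
$C_1$ and $C_2$ be the $G$-classes of $\theta$ and $\Delta^{-1}$. For a
conjugacy class $C_3$ of $G$ set
\[ V(C_1,C_2,C_3)=\{(x,y,z)\in C_1\times C_2\times C_3\mid xyz=1\}. \]
A subset of $\hat G$ is called \emph{irreducible} if it normalizes no proper
parabolic subgroup of $G$.

\begin{thm}\label{thm:rigid}
The classes $C_1$ and $C_2$ have dimension $N+r$. Let $C_3$ be any conjugacy
class of $G$, and let $t\in T$ be conjugate to the semisimple parts of its
elements.
\begin{enumerate}
\item Suppose that $C_3$ is regular and $\alpha(t)\ne-1$ for all roots
$\alpha$. Then $V(C_1,C_2,C_3)$ is a single $G$-orbit, namely that of
\[ c(t)=(\theta t,\ \theta v^{-1},\ vt). \]
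This triple is irreducible. Its stabilizer in $G$ is finite, and is trivial if
$C_G(t)$ is connected.
\item In all other cases $V(C_1,C_2,C_3)$ contains no irreducible triple.
\end{enumerate}
\end{thm}

Bad odd primes are allowed. For $t=1$ and $G$ of type $G_2$, $F_4$ or $E_8$
the classes are those of \cite{GM,GLY} (Lemma~\ref{lem:class}). So the theorem
replaces the character computations of both papers. It also gives explicit
triples over $\ZZ$, where existence had been shown over $\ZZ[1/6]$ or
$\ZZ[1/30]$.

We give two applications. The first uses the freedom in $t$. It concerns type
$E_6$, where the approach of \cite{GM} does not apply and realizations were
known under congruence conditions modulo $19$ \cite[II.8.8, II.8.9]{MM}.

\begin{thm}\label{thm:E6}
Let $p>3$ be a prime and $D=\{1,2,3,5,7,11,19\}$.
\begin{enumerate}
\item If $\bigl(\frac{-d}{p}\bigr)=1$ for some $d\in D$, then the simple group
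$E_6(p)$ is a regular Galois group over $\QQ$.
\item If $\bigl(\frac{-d}{p}\bigr)=-1$ for some $d\in D$, then the simple
group ${}^2E_6(p)$ is a regular Galois group over $\QQ$.
\end{enumerate}
Each of the two conditions holds for a set of primes of density $127/128$.
\end{thm}

The second application uses the explicit form of the triple. For $G$ of type
$E_7$ and $t=1$ our classes are those which Yun attaches to his motivic local
system of that type \cite{Yun}. We determine the group generated in
characteristic $0$.

\begin{thm}\label{thm:E7}
Let $G=E_7(\CC)$. Let $x$ be an involution with centralizer of type $A_7$, let
$y$ be unipotent of type $4A_1$, and suppose that $xy$ is regular unipotent.
Then $\langle x,y\rangle$ is the free product $\ZZ/2\ZZ*\ZZ$. It is conjugate
to a Zariski dense subgroup of infinite index in $E_7(\ZZ)$.
\end{thm}

\noindent\textbf{Remark.} We do not settle the remaining primes in
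Theorem~\ref{thm:E6}, nor the analogue of Theorem~\ref{thm:E7} for $F_4$ and
$E_8$.

\smallskip

The key observation, made in Section~\ref{sec:braid}, is that the unipotent
elements $b_i$ satisfy the braid relations. (In type $A$ they give the Burau
representation at $-1$.) This forces $\Delta$ to have a large centralizer. In
Section~\ref{sec:rigid} we deduce that every invariant function of
$(x,y)\in C_1\times C_2$ is a class function of $xy$, which gives rigidity.
Section~\ref{sec:gen} treats generation of the finite groups, using the
classification of maximal subgroups of positive dimension. The applications
are proved in Sections~\ref{sec:E6} and~\ref{sec:E7}. The idea of proving
thinness with an invariant cone is due to Brav and Thomas \cite{BT}.

\section{A Representation of the Braid Group}\label{sec:braid}

Let $P_i$ be the minimal parabolic subgroup containing $B$ that belongs to
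$\alpha_i$, and let $U_i$ be its unipotent radical. Put
\[ x_i(c)=\varphi_i\mat1c01,\qquad h_i(c)=\varphi_i\mat{1+c}{-c}{c}{1-c}. \]
Then $H_i=h_i(k)$ is a one-parameter unipotent group, and
$b_i=h_i(1)=x_i(2)n_i$.

\begin{lem}\label{lem:braid}
\begin{enumerate}
\item $\theta$ is an involution which inverts $T$, and
$\theta\varphi_i(g)\theta^{-1}=\varphi_i(g^{-\top})$ for all $i$ and $g$.
\item $v\in x_i(2)U_i$ for all $i$.
\item The $b_i$ satisfy the braid relations, and $\Delta$ centralizes every
$H_i$.
\item $C_1$ and $C_2$ have dimension at most $N+r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $n_w$ be the product of the $n_i$ along a reduced word for $w$. If
$w\alpha_j=\alpha_i$, then $n_w\varphi_j(g)n_w^{-1}=\varphi_i(g)$, see
\cite[9.3]{Sp}. Applied to $w=s_iw_0$, this shows that $n_i^{-1}\theta$
centralizes $\varphi_i(\SL_2)$, which gives the formula. The other assertions
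follow since $G$ is adjoint.

(2) Move the factors $n_{i_j}$ in $\Delta$ to the right. This writes $v$ as a
product of root elements, one for each positive root. By the fact just quoted,
the factor for $\alpha_i$ is $x_i(2)$.

(3) Both assertions are identities in the Chevalley group scheme over $\ZZ$,
so we may take $k=\CC$. The braid relations can be checked in the simply
connected groups of rank $2$. In $\SL_3$ we have
\[ b_1b_2b_1=\begin{pmatrix}2&-2&1\\2&-1&0\\1&0&0\end{pmatrix}=b_2b_1b_2, \]
which settles all simply laced types. The groups of types $B_2$ and $G_2$ are
the fixed groups of pinned automorphisms in types $A_3$ and $D_4$. Their
elements $b_i$ become $b_1b_3$ and $b_2$, respectively $b_1b_3b_4$ and $b_2$.
The two sides of the required relation then correspond to reduced words for
the longest element of $A_3$ or $D_4$, so they agree.

In the braid group, conjugation by the lift of $w_0$ permutes the generators
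according to $-w_0$. Hence $\Delta$ commutes with $b_i^c=h_i(c)$ for all
$c\in\ZZ$, and so for all $c\in\CC$.

(4) The group $H_i$ is connected and lies in $P_i$ but not in $B$. So $H_iB$
is dense in $P_i$. By induction $H_{i_1}\cdots H_{i_N}B$ is dense in
$P_{i_1}\cdots P_{i_N}=G$. Thus $\dim C_G(\Delta)\ge\dim G/B=N$. The same
argument applies to $\theta$, with $\varphi_i(\SO_2)$ in place of $H_i$.
\end{proof}

Since $\theta$ inverts $T$, each $\theta t$ is $T$-conjugate to $\theta$. Also
$\theta v^{-1}=\Delta^{-1}$. So $c(t)$ lies in $C_1\times C_2\times G$ and has
product $1$. The semisimple part of $vt$ is conjugate to $t$.

\begin{lem}\label{lem:rank1}
Let $t\in T$ and $a=\alpha_i(t)$.
\begin{enumerate}
\item If $a=-1$, then $c(t)$ normalizes $H_i$.
\item If $a=1$, then $s_it=t$, and $B$ is the only Borel subgroup of $P_i$
containing $vt$.
\item If $a\ne\pm1$, put $h=h_i\bigl(\frac{1-a}{1+a}\bigr)$. Then the Borel
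subgroups of $P_i$ containing $vt$ are $B$ and $hBh^{-1}$, and
$h^{-1}c(t)h=c(s_it)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $a=-1$, conjugation by $t$ transposes the matrix of $h_i(c)$. So $\theta t$
inverts $H_i$, and (1) follows.

Identify $P_i/B$ with $\PP^1$, so that $B$ is the point $\infty$. By
Lemma~\ref{lem:braid}(2), $vt$ acts as $s\mapsto as+2$. This gives (2). If
$a\neq\pm1$, the second fixed point is $2/(1-a)=h\cdot\infty$. Further,
$h^{-1}\theta th=\theta t\cdot(t^{-1}h^\top t)h$, and $(t^{-1}h^\top t)h$ is
the image under $\varphi_i$ of
\[ \frac1{(1+a)^2}
\begin{pmatrix}2&(1-a)/a\\a(a-1)&2a\end{pmatrix}
\begin{pmatrix}2&a-1\\1-a&2a\end{pmatrix}
=\begin{pmatrix}a^{-1}&0\\0&a\end{pmatrix}. \]
Hence $h^{-1}\theta th=\theta t\,\alpha_i^\vee(a^{-1})=\theta\,s_i(t)$. As $h$
commutes with $\Delta$, this proves (3).
\end{proof}

Let $T'$ be the dense open set of those $t\in T$ with $\alpha(t)\ne-1$ for all
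roots $\alpha$.

\begin{prop}\label{prop:irr}
Let $t\in T'$ and $(x,y,z)=c(t)$. Then $z$ is regular and the group
$\Gamma_0=\langle z,xzx\rangle$ is irreducible. If $C_G(t)$ is connected, then
$C_G(\Gamma_0)=1$.
\end{prop}

\begin{proof}
(1) Let $B'$ be a Borel subgroup containing $z$. Choose a reduced word for the
relative position of $B$ and $B'$. The gallery of this type from $B$ to $B'$
is unique, so all its members contain $z$. Apply Lemma~\ref{lem:rank1} along
the gallery. We find that $B'$ is determined by the word, and that the pair
$(c(t),B')$ is conjugate to $(c(t'),B)$ for some $t'\in Wt$. In particular $z$
lies in only finitely many Borel subgroups, so it is regular \cite[1.1]{St65}.

(2) Let $P$ be a parabolic subgroup normalized by $\Gamma_0$, so that
$\Gamma_0\le P$. Some Borel subgroup of $P$ contains $z$. By (1) we may assume
that it is $B$, after changing $t$ within $Wt$. Now
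$xzx=t^{-1}\theta v\theta$, and $\theta v\theta\in U^-$ has a non-trivial
component at every negative simple root. No proper standard parabolic subgroup
contains such an element, so $P=G$.

(3) Write $z=z_sz_u$ and suppose that $C=C_G(z_s)$ is connected. Then $z_u$ is
regular in $C$, and $B\cap C$ is the only Borel subgroup of $C$ containing it.
Hence $C_G(z)\le B$, and so $C_G(xzx)\le xBx=B^-$. Thus $C_G(\Gamma_0)\le T$.
An element of $T$ commuting with $v$ is killed by all simple roots, so it is
trivial.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

We use the Borel--Tits theorem in the following form \cite[17.10]{MT}: a
subgroup of $\hat G$ which normalizes a non-trivial connected unipotent
subgroup of $G$ is not irreducible.

\smallskip

(1) \emph{An irreducible pair in $\hat G\times\hat G$ has a closed $G$-orbit
and a finite stabilizer.} Suppose that the orbit is not closed, or that the
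stabilizer contains a non-trivial torus. Then there is a non-trivial
cocharacter $\lambda$ such that the conjugates of the pair by $\lambda(s)$
have a limit as $s\to0$; in the first case this is the Hilbert--Mumford
theorem \cite{Ke}. The pair then normalizes the parabolic subgroup defined by
$\lambda$, a contradiction. So the connected stabilizer is unipotent, and it
is trivial by the Borel--Tits theorem.

\smallskip

(2) Let $Z$ be the closure of $C_1\times C_2$, an irreducible affine variety.
Consider
\[ G\times T'\to Z,\qquad (g,t)\mapsto g(\theta t,\Delta^{-1})g^{-1}. \]
The image of $(g,t)$ determines $t$ up to $W$. By (1) and
Proposition~\ref{prop:irr} the fibres are therefore finite. The source has
dimension $2(N+r)$. By Lemma~\ref{lem:braid}(4), the map is dominant and
$\dim C_1=\dim C_2=N+r$.

\smallskip

(3) Let $f\in k[Z]^G$. By Lemma~\ref{lem:rank1} the function
$t\mapsto f(\theta t,\Delta^{-1})$ is $W$-invariant on $T'$, hence on $T$. So
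it is the restriction of a class function $f_0\in k[G]^G$ \cite[6.1]{St65}.
Since $f_0(vt)=f_0(t)$, the identity
\[ f(x,y)=f_0\bigl((xy)^{-1}\bigr) \]
holds on the dense set in (2), and therefore on all of $Z$.

\smallskip

(4) Take two pairs in $Z$ whose products have conjugate semisimple parts. By
(3) no invariant function separates them, so their orbit closures meet
\cite[Appendix 1C]{MFK}. If one pair is irreducible, then its orbit is closed
of dimension $\dim G$ and lies in the closure of the other orbit. Hence
\emph{if one of the two pairs is irreducible, they are conjugate.}

\smallskip

(5) Let $t\in T'$. By (4) and Proposition~\ref{prop:irr}, every triple in
$V(C_1,C_2,C_3)$ is conjugate to $c(t)$. There is exactly one regular class
with semisimple part $t$, and it contains $vt$. This proves the first part of
the theorem, and shows that $V(C_1,C_2,C_3)$ is empty if $C_3$ is not regular.

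If $t\notin T'$, we may choose $t$ in its $W$-orbit with $\alpha_i(t)=-1$ for
some $i$. Then $c(t)$ is not irreducible, by Lemma~\ref{lem:rank1}(1). By (4),
no triple in $V(C_1,C_2,C_3)$ is irreducible. \qed

\smallskip

We now identify the classes in the exceptional groups. By its dimension, $C_1$
consists of the involutions with centralizer of type $A_1\tilde A_1$,
$A_1C_3$, $C_4$, $A_7$, $D_8$ for $G=G_2$, $F_4$, $E_6$, $E_7$, $E_8$,
respectively.

\begin{lem}\label{lem:class}
Suppose that the characteristic is $0$ or good, and let $y=y_sy_u\in C_2$.
\begin{enumerate}
\item For $G=G_2$, $E_7$, $E_8$ the element $y$ is unipotent, of type
$\tilde A_1$, $4A_1$, $4A_1$, respectively.
\item For $G=F_4$, $E_6$ the element $y_s$ is an involution with centralizer
of type $B_4$, $F_4$, respectively, and $y_u$ is a long root element of that
centralizer and of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
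We have $\Delta^2=v\cdot\theta v\theta\ne1$, because $U\cap U^-=1$. Put
$C=C_G(y_s)^\circ$. The class of $y_u$ in $C$ has dimension $\dim C-N$. If
this is $0$, then $C$ is one of the five centralizers just listed and $y=y_s$
is an involution, which is false. By the standard description of semisimple
centralizers, the other possibilities with $y_s\ne1$ are these:
\[ \begin{array}{c|c|c|c|ccc|cc}
G&G_2&F_4&E_6&\multicolumn{3}{c|}{E_7}&\multicolumn{2}{c}{E_8}\\ \hline
C&A_2&B_4&F_4&E_6T_1&D_6A_1&D_6T_1&E_7A_1&E_7T_1\\
\dim C-N&2&12&16&16&6&4&16&14
\end{array} \]
Only $B_4$ and $F_4$ have a unipotent class of the indicated dimension, namely
that of the long root elements \cite[13.1]{Ca}. This settles $E_6$, where
$y_s\notin G$. It also shows that $y$ is unipotent in the cases of (1), and
the dimension then determines its class.

For $F_4$ it remains to exclude the unipotent class $A_1+\tilde A_1$. View
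$F_4$ as the fixed group of $\gamma$ in $E_6$. The elements $\Delta$ of the
two groups differ by the commuting involution $\gamma$, so they have the same
square. This square is a root element of $E_6$, whereas $A_1+\tilde A_1$ lies
in the class $3A_1$ of $E_6$.
\end{proof}

\section{A Generation Result}\label{sec:gen}

In this section $p>3$, $k=\bar\FF_p$, and $G$ has type $F_4$ or $E_6$. Let $F$
be the Frobenius map of an $\FF_p$-structure on $G$, and let $S=O^{p'}(G^F)$
be the associated simple group.

The module $\fg=\Lie G$ is irreducible. It carries a non-degenerate invariant
form such that $(\ad e)^2f=-2(e,f)e$ for all long root vectors $e$ and all
$f\in\fg$. We write $\exp(e)$ for the root element acting as
$1+\ad e+\frac12(\ad e)^2$. For a subgroup $H\le G^F$ let $\cE(H)$ be the set
of long root vectors $e$ with $\exp(e)\in H$. Let $M(H)$ be the closed
connected group generated by the root subgroups $\exp(ke)$ with $e\in\cE(H)$.

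\begin{lem}\label{lem:root}
If $M(H)=G$, then $H$ contains $S$.
\end{lem}

\begin{proof}
(1) Put $\cE=\cE(H)\subset\fg^F$. The $k$-span of $\cE$ is stable under
$\exp(ce)$ for $e\in\cE$ and $c\in\FF_p$. Since $\exp(ce)$ is quadratic in
$c$, the same holds for all $c\in k$. So this span is $\fg$, and $\cE$ spans
$\fg^F$ over $\FF_p$.

(2) Choose $e,f\in\cE$ with $(e,f)\ne0$. They define an $F$-stable grading
$\fg=\bigoplus_{j=-2}^2\fg_j$ with $\fg_2=ke$ and $\fg_{-2}=kf$. Let $Q$ and
$Q^-$ be the unipotent radicals of the stabilizers of $ke$ and $kf$. Then
$Z(Q)=\exp(ke)$ and $Q/Z(Q)\cong\fg_1$. Let $A\le\fg_1^F$ be the image of
$H\cap Q$. We claim that $[e,f'_{-1}]\in A$ for every $f'=\sum f'_j\in\cE$.

If $(e,f')=0$, then $e'=\exp(f')e=e+[f',e]$ lies in $\cE\cap\Lie Q$. So
$\exp(e')\in H\cap Q$, and its image is $[f'_{-1},e]$.

If $(e,f')\ne0$, then $f'=c\,qf$ with $c\in\FF_p^\times$ and $q\in Q^F$,
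because $Q$ acts simply transitively on the long root lines opposite to $ke$.
Let $a\in\fg_1$ be the image of $q$. The group
$\langle\exp(e),\exp(f)\rangle\cong\SL_2(p)$ contains an involution $\tau$
acting as $(-1)^j$ on $\fg_j$. Using $f'$ in place of $f$ we see that
$q\tau q^{-1}\in H$. So $q\tau q^{-1}\tau\in H\cap Q$, and its image is $2a$.
Finally, $[e,f'_{-1}]=c\,[e,[a,f]]$ is an $\FF_p$-multiple of $a$. This proves
the claim.

(3) The map $\ad e\colon\fg_{-1}\to\fg_1$ is bijective, so $A=\fg_1^F$ by (1)
and (2). As $Z(Q)^F=\langle\exp(e)\rangle$, we get $Q^F\le H$. Likewise
$(Q^-)^F\le H$. These two groups generate a non-trivial normal subgroup of
$G^F$, and any such subgroup contains $S$.
\end{proof}

\begin{thm}\label{thm:gen}
Let $G$ have type $E_6$. Suppose that $t\in T'$ has connected centralizer and
is not conjugate to $t^{-1}$. If $(x,y,z)$ is a conjugate of $c(t)$ fixed by
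$F$, then $\langle x,y\rangle$ contains $S$.
\end{thm}

\begin{proof}
(1) By Lemma~\ref{lem:class}, $u=y^2=(xzx)^{-1}z^{-1}$ is a root element, say
$u=\exp(e)$. By Proposition~\ref{prop:irr} the group
$\Gamma_0=\langle z,u\rangle$ is irreducible and has trivial centralizer. It
suffices to show that $M=M(\Gamma_0)$ equals $G$.

Otherwise $M\Gamma_0$ lies in a maximal closed subgroup $L$ of positive
dimension, which is not parabolic, and $u\in L^\circ$. By Liebeck and Seitz
\cite[Corollary~2 and \S10]{LS}, $L$ is one of
\[ F_4,\ C_4,\ G_2,\ \PGL_3.2,\quad T.W,\quad A_1A_5,\quad D_4T_2.S_3,\quad
A_2G_2,\ A_2^3.S_3. \]

(2) In the first four groups every semisimple element is conjugate to its
inverse, so they do not contain $z_s$. The case $L^\circ=T$ is impossible
since $u\in L^\circ$. The group $A_1A_5$ has a central involution, which would
centralize $\Gamma_0$. In $D_4T_2.S_3$ the element $u$ centralizes $T_2$,
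while $z$ acts on the character group of $T_2$ with $\det(1-z)\in\{0,3\}$.
Since $p\ne3$, we again get $C_G(\Gamma_0)\ne1$.

(3) In the last two cases write $e=\sum e_j$ according to the simple factors
$L_j$ of $L^\circ$, with $e_1\ne0$. The Killing form of $\Lie L_1$ is
non-degenerate, so $(\ad e_1)^2\neq0$ on $\Lie L_1$. But $(\ad e)^2$ has image
$ke$, so $e\in\Lie L_1$. Thus the other factors centralize $e$, and hence $u$.

Suppose that $z$ does not permute the factors transitively. The product of the
factors outside the orbit of $L_1$ is then a non-trivial semisimple group,
centralized by $u$ and normalized by $z$. The element $z$ has infinitely many
fixed points in it \cite[10.12]{St68}, a contradiction. So $L=A_2^3.S_3$ and
$z$ maps to a $3$-cycle. But then $\Gamma_0$ centralizes $Z(L^\circ)$, which
has order $3$.
\end{proof}

\noindent\textbf{Remark.} Let $G=F_4$ and $t=1$. The maximal subgroups of
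positive dimension containing a regular unipotent element are parabolic or of
type $A_1$ \cite{SS}, and the latter contain no root elements. So
Lemma~\ref{lem:root} shows that $c(1)$ generates $F_4(p)$. With
Theorem~\ref{thm:rigid} this gives a computer-free proof of
\cite[Theorem~1.1]{GLY}.

\section{Proof of Theorem \ref{thm:E6}}\label{sec:E6}

Let $G$ have type $E_6$. For $d\in D$ let $\chi_d$ be the quadratic character
of $\QQ(\sqrt{-d})$, and let $n$ be its conductor.

\begin{lem}\label{lem:t}
If the characteristic does not divide $6n$, there is $t\in T'$ of order $n$
with the following properties: $C_G(t)$ is connected, $t$ is not conjugate to
$t^{-1}$, and $t^m$ is conjugate to $t^{\chi_d(m)}$ for all $m$ prime to $n$.
\end{lem}

\begin{proof}
These properties depend only on the roots and the action of $W$ on the
$n$-torsion of $T$, so we may work over $\CC$. Since $\chi_d(-1)=-1$, the last
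one needs checking only when $\chi_d(m)=1$. The centralizer is automatically
connected if $3\nmid n$. Put $\zeta=e^{2\pi i/n}$.

(1) For $d=1,3$ take $t=\lambda(\zeta)$, where $\lambda$ is a minuscule
coweight. The roots take the values $1,\zeta^{\pm1}$ at $t$, and these
determine their values $0,\pm1$ at $\lambda$. So $wt=t^{\pm1}$ if and only if
$w\lambda=\pm\lambda$. The stabilizer of $\lambda$ is generated by
reflections, and $-\lambda\notin W\lambda$, as required.

(2) For $d=19$ take $w\in W$ whose characteristic polynomial is the ninth
cyclotomic polynomial. It splits modulo $19$. Let $t$ be an eigenvector of $w$
in the $19$-torsion of $T$. The eigenvalue generates the squares modulo $19$.
If $t$ were conjugate to $t^{-1}$, then $W$ would have an element of order
$18$, which is not the case.

(3) In the remaining cases take the image of
$\tilde t=\operatorname{diag}(\zeta^{a_1},\dots,\zeta^{a_6})$ in the subsystem
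subgroup $\SL_6$ of the simply connected group:
\[ \begin{array}{c|c|l|l}
d&n&(a_1,\dots,a_6)&\text{trace in dimension }27\\ \hline
2&8&(1,1,3,3,4,4)&-7-8\sqrt{-2}\\
5&20&(1,3,7,9,10,10)&-6-4\sqrt{-5}\\
7&7&(1,1,2,2,4,4)&(-9-7\sqrt{-7})/2\\
11&11&(0,1,3,4,5,9)&(-1-\sqrt{-11})/2
\end{array} \]
The roots take the values $1$, $\zeta^{a_i-a_j}$ and $\zeta^{a_i+a_j+a_l}$
with $i,j,l$ distinct, and none of these is $-1$. Multiplication by an element
of $\ker\chi_d$ permutes the $a_i$ modulo $n$. The traces are computed from
the restriction $\Lambda^2V\oplus V^*\oplus V^*$ of the $27$-dimensional
module to $\SL_6=\SL(V)$. They are not real, so $\tilde t$ is not conjugate to
its inverse. As $3\nmid n$, the same holds for its image $t$.
\end{proof}

Now let $p>3$ with $p\nmid d$, let $k=\bar\FF_p$, and choose $t$ as in the
lemma. Let $F$ be the split Frobenius map if $\chi_d(p)=1$, and its composite
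with $\gamma$ otherwise. Then $S$ is $E_6(p)$, respectively ${}^2E_6(p)$.

Elements of $\hat G\setminus G$ interchange the classes of $t$ and $t^{-1}$.
So $F(t)$ is conjugate to $t$ in both cases. By Theorem~\ref{thm:rigid} the
orbit of $c(t)$ is $F$-stable, and by Lang's theorem it contains an $F$-fixed
triple $(x,y,z)$. Put $\Gamma=\langle x,y\rangle\le\hat G^F$. Then
$S\le\Gamma$ by Theorem~\ref{thm:gen}. Moreover $C_{\hat G}(\Gamma)=1$, since
no element outside $G$ preserves the class of $z$.

Let $\Pi$ be the fundamental group of $\PP^1_\QQ\setminus\{0,1,\infty\}$ and
$\Pi_0$ its geometric subgroup. Let $\rho\colon\Pi_0\to\Gamma$ send the
standard inertia generators to $x,y,z$. Let $\sigma\in\Pi$ have cyclotomic
character $m$. Then $\pi\mapsto\rho(\sigma\pi\sigma^{-1})$ sends these
generators to $\Gamma$-conjugates of $x^m,y^m,z^m$ \cite[I.2]{MM}. The classes
$C_1$ and $C_2$ are stable under $\hat G$. We have $x^m=x$, and $y^m\in C_2$
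by Lemma~\ref{lem:class}. The element $z^m$ is regular, with semisimple part
conjugate to $t^{\pm1}$.

By Theorem~\ref{thm:rigid} there is therefore a unique $g_\sigma\in\hat G$
with
\[ \rho(\sigma\pi\sigma^{-1})=g_\sigma\rho(\pi)g_\sigma^{-1}
\qquad(\pi\in\Pi_0). \]
By uniqueness, $g_\sigma$ is fixed by $F$, and $\sigma\mapsto g_\sigma$ is a
continuous homomorphism $\rho\colon\Pi\to\hat G^F$ extending the given one.

The group $\hat G^F/S$ is $S_2$ or $S_3$, and $x$ and $y$ map to
transpositions. As $\Gamma/S$ is normal in $\rho(\Pi)/S$ and contains a
transposition, $\rho(\Pi)=\Gamma$. We obtain a geometrically connected
$\Gamma$-cover $X\to\PP^1_\QQ$.

The cover $X/S\to\PP^1_\QQ$ has group $S_2$ or $S_3$, with ramification
indices $(2,2,1)$ or $(2,2,3)$. So $X/S$ has genus $0$. Its reduced fibre over
$0$ has degree $1$ or $3$, and hence $X/S\cong\PP^1_\QQ$. The cover $X\to X/S$
is the required regular realization of $S$.

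Finally, the seven numbers $-d$ are independent modulo squares. So each
condition in the theorem fails for a set of primes of density $2^{-7}$. \qed

\section{Proof of Theorem \ref{thm:E7}}\label{sec:E7}

By Theorem~\ref{thm:rigid} and Lemma~\ref{lem:class} we may take $x=\theta$
and $y=\Delta^{-1}$. Then $\Gamma=\langle x,y\rangle\le E_7(\ZZ)$.

\smallskip

(1) We lift $\theta,\Delta,v$ to the simply connected group by their defining
products, and let them act on the $56$-dimensional module with highest weight
$\varpi_7$ (Bourbaki numbering). This module has a basis $(e_\mu)$, indexed by
the weights, in which $\varphi_i(g)$ acts on each pair
$(e_\mu,e_{\mu-\alpha_i})$ by the matrix $g$.

The \emph{depth} of $\mu$ is the height of $\varpi_7-\mu$. It takes all values
from $0$ to $27$. Put $\eps_\mu=(-1)^{\operatorname{depth}\mu}$, so that
$\eps_{-\mu}=-\eps_\mu$. The element $\theta$ sends $e_{\varpi_7}$ to
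$e_{-\varpi_7}$ and conjugates each group element to its inverse transpose.
Hence
\[ \theta e_\mu=\eps_\mu e_{-\mu},\qquad\theta^{-1}=\theta^\top=-\theta. \]
Put $A_m=\Delta^m\theta^{-1}$. Then $A_1=v$ and $A_{-m}=-A_m^\top$. We will
show that $A_m$ has non-negative entries for all $m\ge1$.

\smallskip

(2) Each $b_i$ fixes $\xi=\sum e_\mu$. So the lift $\Delta$ is unipotent; let
$E=\log\Delta$. The class $4A_1$ has Jordan blocks $4,3^6,2^{14},1^6$ on this
module. Thus $E^4=0$ and $E^3$ has rank $1$.

Up to scalars, $\xi$ is the only vector fixed by all $b_i$, and
$e_\mu\mapsto\eps_\mu$ is the only such linear form. Since $E^3$ commutes with
the $b_i$, we get $E^3\theta^{-1}=6cJ$ for some scalar $c$, where $J$ is the
matrix with all entries $1$. Therefore
\begin{equation}\label{eq:sym}
v+v^\top=A_1-A_{-1}=2E\theta^{-1}+2cJ.
\end{equation}
The diagonal of $E\theta^{-1}$ vanishes, since $2\mu$ is neither a root nor
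zero. So $c=1$. The cubic polynomial $m\mapsto A_m$ is determined by its
leading coefficient $J$ and its values at $0,\pm1$:
\begin{equation}\label{eq:Am}
A_m=(m^3-m)J+\tfrac{m^2+m}2\,v-\tfrac{m^2-m}2\,v^\top-(m^2-1)\theta^{-1}.
\end{equation}

\smallskip

(3) Write $E=h+\sum c_\alpha X_\alpha$ in a Chevalley basis, with
$h\in\Lie T$. The $X_\alpha$ act by matrices with entries $0,\pm1$. The
element $E$ commutes with
$u_i=\log b_i=\alpha_i^\vee-X_{\alpha_i}+X_{-\alpha_i}$.

Decompose $\fg$ under the $i$-th subalgebra $\mathfrak{sl}_2$. The
$2$-dimensional summands give $c_\beta=\pm c_{\beta+\alpha_i}$. The component
of $E$ in $\mathfrak{sl}_2$ itself must be a multiple $\kappa_iu_i$, so
$\alpha_i(h)=2\kappa_i$ and $c_{\pm\alpha_i}=\mp\kappa_i$. Thus
$c_\alpha=\pm\kappa$ for all roots $\alpha$, where $\kappa=\kappa_7$.

In $\mathfrak{sl}_3$ the common centralizer of $u_1$ and $u_2$ is spanned by
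the traceless part of $(1,1,1)^\top(1,-1,1)$. This shows that
$\kappa_i=-\kappa_j$ for adjacent nodes. Hence $h=\kappa h_0$, where
$\alpha_i(h_0)=2$ for $i=2,3,5,7$ and $\alpha_i(h_0)=-2$ for $i=1,4,6$. That
is,
\[ h_0=2\alpha_1^\vee+5\alpha_2^\vee+6\alpha_3^\vee+8\alpha_4^\vee
+7\alpha_5^\vee+4\alpha_6^\vee+3\alpha_7^\vee. \]

\smallskip

(4) We have $\varpi_7(h_0)=3$, and so $\eps_\mu\,\mu(h_0)\equiv3\pmod4$ for
all weights $\mu$. Start from $\varpi_7$ and subtract in turn
\[ \alpha_7+\alpha_6,\quad\alpha_5+\alpha_4,\quad\alpha_3+\alpha_1,\quad
\alpha_2+\alpha_4,\quad\alpha_5+\alpha_6,\quad\alpha_3+\alpha_4. \]
This gives a set $\Omega$ of seven weights, of depths $0,2,\dots,12$, with
$\mu(h_0)=3$. Now
\[ \sum_\mu\mu(h_0)^2=12\,(h_0,h_0)=168=14\cdot9+42. \]
So the $42$ weights outside $\pm\Omega$ have $\mu(h_0)=\pm1$. It follows that
$\eps_\mu\,\mu(h_0)$ equals $3$ on $\pm\Omega$ and $-1$ elsewhere.

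By \eqref{eq:sym}, the $(\mu,-\mu)$ entry of $v+v^\top$ is
$2+2\kappa\,\eps_\mu\,\mu(h_0)$. Take $\mu$ of depth $13$, so that
$\mu\notin\pm\Omega$. The weights $\mu$ and $-\mu$ are incomparable, since
their depths differ by $1$ and $2\mu$ is not a root. As $v\in U$, the entry
vanishes. Hence $\kappa=1$.

\smallskip

(5) We have $v_{\mu\nu}=0$ unless $\mu\ge\nu$. So \eqref{eq:sym} now gives the
following description of $v$:
\begin{itemize}
\item the diagonal entries are $1$;
\item $v_{\mu\nu}\in\{0,2,4\}$ for $\nu\ne\pm\mu$;
\item $v_{\mu,-\mu}=8$ for $\mu\in\Omega$, and $v_{\mu,-\mu}=0$ otherwise.
\end{itemize}
The only non-zero entries of $\theta^{-1}$ are $\eps_\mu$, in the positions
$(\mu,-\mu)$. Note that $\eps_\mu=-1$ on $-\Omega$. For $m\ge2$, equation
\eqref{eq:Am} gives
\[ (A_m)_{\mu\nu}\ge\begin{cases}
m^3-m-2(m^2-m)=m(m-1)^2,&\nu\ne-\mu,\\
m^3-m-4(m^2-m)+(m^2-1)=(m-1)^3,&\nu=-\mu\in\Omega,\\
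m^3-m-(m^2-1)=(m+1)(m-1)^2,&\nu=-\mu\notin\Omega.
\end{cases} \]
So all entries of $A_m$ are positive for $m\geq2$.

\smallskip

(6) For every $m\ne0$, one of $\pm A_m$ is therefore a non-negative matrix
with positive diagonal and some positive entry off the diagonal. These
properties are inherited by products. So no product $A_{m_1}\cdots A_{m_s}$
with $s\ge1$ and all $m_j\ne0$ is a monomial matrix.

Every non-trivial reduced word in $x$ and $y$, other than $x$, lifts to
$\pm\theta^aA_{m_1}\cdots A_{m_s}\theta^b$ for such a product. Since $\theta$
is monomial, this lift is not $\pm1$. Thus $\Gamma\cong\ZZ/2\ZZ*\ZZ$. In
particular $\Gamma$ contains no subgroup $\ZZ^2$, so it has infinite index in
$E_7(\ZZ)$.

The Zariski closure of $\Gamma$ is irreducible. Its identity component
contains the regular unipotent element $v$ and the non-regular unipotent
element $y\ne1$. The maximal subgroups of positive dimension in $E_7(\CC)$
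containing a regular unipotent element are parabolic or of type $A_1$
\cite{SS}. So $\Gamma$ is Zariski dense. \qed

\end{document}
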